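\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\title{Non-Linear Gates Help Compute Linear Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Almost every $n\times n$ matrix $A$ over $\F_2$ needs $\Omega(n^2/\log n)$ wires in any circuit of parity gates computing $x\mapsto Ax$. Jukna and Schnitger conjectured that such a bound also holds for depth-2 circuits with \emph{arbitrary} gates. Ko and Weinstein showed that this question stands in the way of \Pat's communication approach to the Multiphase Conjecture. We prove that non-linear computation gives a polynomial advantage:
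\begin{itemize}
\item Every $n\times n$ matrix has a depth-2 circuit with $O(n^{1.999})$ wires.
\item Every matrix with $n$ columns and polynomially many rows can be computed in Valiant's common bits model with $n^{1-\delta}$ common bits and $n^{1-\delta}$ input bits per output. The same holds for every polynomial map of bounded degree.
\item For every $\eps>0$ and every large enough polynomial $k=k(n)$, every $k\times n$ matrix has a non-adaptive data structure with $k^{1-\delta}$ bits and $n^{\eps}$ probes. Linear data structures of this size need $\Omega(n/\log n)$ probes.
\end{itemize}
The main step is a majority vote among linear schemes, taken in a tensor power. It reduces the dimension of the error space in the way an ordinary vote reduces an error probability.
\end{abstract}

\section{Introduction}

How much information has to be moved in order to compute a linear operator $x\mapsto Ax$? If the circuit or data structure is itself linear, counting answers this for a typical matrix. For example, almost all $n\times n$ matrices over $\F_2$ need $\Omega(n^2/\log n)$ wires in a circuit of parity gates, and Lupanov's construction \cite{Lup56} matches this bound in depth 2. Counting breaks down when gates may compute arbitrary functions, because the truth table of one gate of fan-in $2\log n$ is already as long as $A$. It has nevertheless been widely expected that non-linear gates are of little use for a linear task (see the discussion in \cite{Ko25}). Jukna and Schnitger made this precise.

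\begin{conj}[\cite{JS10}]\label{conj:js}
Some linear operators $\F_2^n\to\F_2^n$ require $\Omega(n^2/\log n)$ wires in depth-2 circuits with arbitrary gates.
\end{conj}

They proved the conjecture when all output gates are linear, and also when all middle gates are linear.

The question also underlies \Pat's program for polynomial lower bounds on dynamic data structures \cite{Pat10}. His \emph{Multiphase Game} is played on a matrix $A\in\{0,1\}^{k\times n}$ with rows $A_1,\dots,A_k$, a vector $x\in\{0,1\}^n$ and an index $i\in[k]$:
\begin{itemize}
\item Charlie sees $A$ and $x$, and privately sends advice $U$ to Bob.
\item Alice, who sees $A$ and $i$, and Bob, who sees $x$ and $i$, then exchange a transcript $\Pi$ to compute a function of $A_i$ and $x$, such as disjointness or inner product.
\end{itemize}
Ko and Weinstein \cite{KW20} proved a lower bound for restricted protocols in this game. They also showed that a polynomial lower bound for general protocols would give polynomial wire lower bounds for a linear operator against arbitrary gates. Their work left open whether this is a limitation of our proofs, or whether non-linear algorithms really are stronger.

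We show that they are stronger. To our knowledge, the next theorem is the first asymptotic improvement of Lupanov's bound that applies to all matrices. It refutes Conjecture~\ref{conj:js}.

\begin{theorem}[Circuits]\label{thm:circuit}
For every $A\in\{0,1\}^{n\times n}$, the operator $x\mapsto Ax$, over $\F_2$ or over the Boolean semiring, is computed by a depth-2 circuit with arbitrary gates and $O(n^{1.999})$ wires.
\end{theorem}

Our main theorem has a smaller exponent but is much more general. It concerns Valiant's \emph{common bits model} \cite{Val77}, in which each output sees a short string $h(x)$ shared by all outputs, together with its own fixed set of input bits.

\begin{theorem}[Main Theorem]\label{thm:main}
For all integers $\gamma,D\ge1$ there is $\delta>0$ such that the following holds for all large $n$ and all $k\le n^\gamma$. There are sets $J_1,\dots,J_k\subseteq[n]$, each of size at most $n^{1-\delta}$, with this property. For any $n$-variate polynomials $y_1,\dots,y_k$ of degree at most $D$ over a field with at most $n^\gamma$ elements, there are a map $h:\{0,1\}^n\to\{0,1\}^s$ with $s\le n^{1-\delta}$ and functions $g_1,\dots,g_k$ such that
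\[
y_i(x)=g_i\big(h(x),\,x|_{J_i}\big)\qquad\text{for all }x\in\{0,1\}^n,\ i\in[k].
\]
\end{theorem}

If $y(x)=Ax$ and the functions $h,g_i$ are linear, such a representation writes $A$ as a low-rank matrix plus a row-sparse one. Almost all matrices are rigid, so this forces $s+\max_i|J_i|=\Omega(n)$. Theorem~\ref{thm:main} says that \emph{no} matrix is that rigid against non-linear computation, even one with $n^{100}$ rows. This refutes the linearization conjecture of \cite{JS11}, and shows that the min-rank conjecture of the same paper fails for almost every matrix, with a suitable pattern of stars (Section~\ref{sec:implications}).

\paragraph{Implications to static data structures.}
In cell-probe terms, Theorem~\ref{thm:main} answers any fixed polynomial-size set of linear queries using $n+n^{1-\delta}$ bits of memory and $O(n^{1-\delta})$ non-adaptive probes. With more memory, the number of probes drops much further.

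\begin{theorem}[Few Probes]\label{thm:probes}
For every $\eps>0$ there are $\delta>0$ and $\gamma_0$ such that the following holds for every integer $\gamma\ge\gamma_0$, all large $n$, and $k=n^\gamma$. For every $A\in\{0,1\}^{k\times n}$, a vector $x\in\{0,1\}^n$ can be stored in $k^{1-\delta}$ bits so that each integer $\langle A_i,x\rangle$ is determined by $n^\eps$ of these bits. The probed positions depend on $i$, but not on $A$ or $x$.
\end{theorem}

For almost every $A$, a linear data structure over $\F_2$ with at most $k/2$ bits needs $\Omega(n/\log k)$ probes. The gap between linear and non-linear query time can therefore be $n^{1-\eps}$ for any $\eps>0$.

\paragraph{Implications to the Multiphase Game.}
Both theorems give protocols in which Bob sends one message and Alice announces the answer (Corollary~\ref{cor:game}). For instance, $n^{1-\delta}$ bits of advice that do not depend on $i$ make each of $n^{100}$ inner products computable with $O(n^{1-\delta})$ communication. Our results do not settle the dynamic Multiphase Conjecture, and they do not rule out an $n^{1+\eps}$ wire lower bound for small $\eps$. We return to these limits in Section~\ref{sec:discussion}.

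\paragraph{Comparison to previous work.}
The known wire lower bounds for linear operators against arbitrary gates are near-linear \cite{GHKPV13,Ko25}. For data structures, Ko \cite{Ko25} proved that a random operator needs $\Omega(\min\{\log(k/s),\,n/\log s\})$ probes with $s$ bits of memory. For the dynamic Multiphase problem, the best cell-probe lower bound we know of is $\Omega((\log n/\log\log n)^2)$ \cite{Ko26}.

Non-linearity was known to help in several special situations. Jukna \cite{Juk10} and Drucker \cite{Dru12} gave very small circuits that compute $Ax$ correctly on unit vectors $x$. Kedlaya and Umans \cite{KU11} gave a non-linear data structure for polynomial evaluation, an operator for which no comparable linear lower bound is known. Lubetzky and Stav \cite{LS09} showed that non-linear index codes beat linear ones. A counterexample to the min-rank conjecture can already be read off their codes, but there the operator is the identity and the wiring is prescribed, so no circuit separation follows. The closest upper bounds in spirit are those of Pudl\'ak, R\"odl and Sgall \cite{PRS97} for permutation operators, and the simultaneous protocol of Babai, G\'al, Kimmel and Lokam \cite{BGKL03} for the addressing function, which was our starting point.

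Several of our ingredients are borrowed. Replicated secret sharing is due to Ito, Saito and Nishizeki \cite{ISN87}, and its use for evaluating low-degree polynomials is standard in private information retrieval \cite{BIK05}. One correction serving a whole group of receivers is the principle of coded caching \cite{MN14}. The design in Lemma~\ref{lem:d1} adapts the finite-difference form of two-server retrieval \cite{BIM00,HR25}. The split into a low-rank and a sparse part in Lemma~\ref{lem:d2} follows the non-rigidity proofs for Kronecker products \cite{AW17,Alm21}. Fact~\ref{fact:maj} is a multilinear relative of modulus-amplifying polynomials \cite{BT94}. What is new here is the compression step of Lemma~\ref{lem:step}, its recursive use, and the resulting theorems.

\section{Technical Overview}

Think of each coordinate of $y=Ax$ as belonging to a player who sees only a small linear sketch of $x$. We look for a fixed low-dimensional subspace $C$ such that the players can compute, each for their own coordinate, a vector congruent to $y$ modulo $C$. The difference lies in $C$, so it has a short description and can be supplied as advice.

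Corrections add up inside $C$, so it suffices to handle one entry of $A$ at a time. That is, we only need to produce the vector $x_j\one_p$, which is $x_j$ at player $p$ and zero elsewhere. For the same reason, we may cut $x$ into slabs of $b$ bits, where $b$ is a small power of $n$, and use the same $C$ for every slab. The proof has three steps.

\medskip\noindent$\bullet$ \textbf{A linear guess for one coordinate.}
We arrange the sketches so that, for each $j\in[b]$, the players split into teams, and in each team $x_j$ is a sum of shares, each known to all members but one. Let $u$ be a share in the team $T$ of player $p$. If $p$ knows $u$, then $p$ outputs it. Otherwise all other members of $T$ know $u$ and output $-u$, which gives $u\one_p-u\one_T$. In total the players obtain $x_j\one_p$ up to an error in the space $C_j$ of vectors that are constant on teams. This space has relative dimension $\rho=b^{-c}$ for a small $c>0$.

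So far nothing has been gained. The bound $b\rho$ on the relative dimension of $\sum_jC_j$ exceeds $1$. This is unavoidable, since the scheme is linear and counting rules out good linear schemes.

\medskip\noindent$\bullet$ \textbf{A majority vote in a tensor power.}
Now let an output be a \emph{triple} of players, who pool their sketches. There are three guesses for the bit $x_j$, one in each tensor factor. Combine them with the majority polynomial
\[
M(t_1,t_2,t_3)=t_1t_2+t_1t_3+t_2t_3-2t_1t_2t_3 .
\]
Because $x_j\in\{0,1\}$, all first-order error terms cancel. Every remaining error term has at least two tensor factors in $C_j$, so the errors lie in a space of relative dimension at most $3\rho^2$. With $2E-1$ guesses we get $O(\rho^E)$. For a large constant $E$ this survives the sum over $j$, while the sketches have grown only by a constant factor. This is where non-linearity enters, and it proves Theorem~\ref{thm:circuit}.

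\medskip\noindent$\bullet$ \textbf{Compressing the advice again.}
The advice is a shorter list of bounded-degree polynomials, each a sum of functions of single slabs. A product of $\Delta$ shares is still known to all but $\Delta$ members of a team, so the same argument applies to such polynomials, with slabs in the role of bits. Repeating the step on the advice shrinks it below $n$ and gives Theorem~\ref{thm:main}. Repeating it on the sketches shrinks the number of probes and gives Theorem~\ref{thm:probes}.

\section{Preliminaries}

\subsection{Basic Facts}

We write $\Ent$ for the binary entropy function. The notation $\tilde O$ hides factors polylogarithmic in $n$.

\begin{fact}[Tail Bounds]\label{fact:tail}
A sum of $L$ independent $\{0,1\}$ variables exceeds its mean by at least $\lambda L$ with probability at most $e^{-2\lambda^2L}$, and the same holds for the lower tail. For $\alpha\le1/2$ we have $\sum_{i\le\alpha L}\binom Li\le2^{\Ent(\alpha)L}$. If $\alpha L$ is an integer, then $\binom L{\alpha L}\ge2^{\Ent(\alpha)L}/(L+1)$.
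\end{fact}

\begin{fact}[Partition into Codes]\label{fact:greedy}
For $\alpha\le1/2$, the cube $\{0,1\}^\ell$ can be partitioned into at most $2^{\Ent(\alpha)\ell}$ classes so that distinct words of a class are at distance more than $\alpha\ell$.
\end{fact}
\begin{proof}
Color greedily. Each word conflicts with at most $2^{\Ent(\alpha)\ell}-1$ others.
\end{proof}

\begin{fact}[Majority]\label{fact:maj}
Let $f=2E-1$, and let $M=\sum_{J\subseteq[f]}m_J\prod_{l\in J}t_l$ be the multilinear integer polynomial that equals the majority function on $\{0,1\}^f$. For $y\in\{0,1\}$, every monomial of $M(y+t_1,\dots,y+t_f)-y$ has degree at least $E$.
\end{fact}
\begin{proof}
$M$ vanishes on Boolean points of weight less than $E$. By M\"obius inversion, $m_J=0$ for $|J|<E$. This is the case $y=0$. Majority is self-dual, so $M(1+t_1,\dots,1+t_f)=1-M(-t_1,\dots,-t_f)$, which gives the case $y=1$.
\end{proof}

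\subsection{Circuits and Data Structures}

A depth-2 circuit has a layer of middle gates that read inputs, and a layer of output gates that read middle gates. Gates compute arbitrary Boolean functions, and the cost is the number of wires. A static data structure for $A$ stores a function of $x$ and answers query $i$ by probing stored bits. In both models $A$ is fixed in advance and computation is free. The following standard bounds are used only for comparison.

\begin{fact}[Linear Schemes]\label{fact:count}
Let $k\ge n$. All but an $o(1)$ fraction of the matrices $A\in\F_2^{k\times n}$ satisfy the following.
\begin{enumerate}
\item[(a)] $A$ is not the sum of a matrix of rank at most $n/8$ and a matrix with at most $n/8$ ones per row.
\item[(b)] If $A=ZV$, where $V$ has at most $k/2$ rows, then some row of $Z$ has $\Omega(n/\log k)$ ones.
\end{enumerate}
\end{fact}
\begin{proof}
There are at most $2^{(k+n)n/8+\Ent(1/8)kn}\le2^{0.8kn}$ sums as in (a). There are at most $2^{kn/2}k^{kt}$ products as in (b) in which $Z$ has at most $t$ ones per row.
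\end{proof}

\section{Non-Linear Schemes for All Linear Operators}

\paragraph{Notations.}
Fix a field $\F$. We write $e_j$ for a unit vector of $\F^b$. For a finite set $P$, we write $\one_T\in\F^P$ for the indicator of $T\subseteq P$, and $\one_p$ for $\one_{\{p\}}$.

\begin{definition}[Sharing Design]\label{def:design}
A \emph{$(b,\rho,\kappa)$-design} consists of a finite set $P$ of \emph{players}, a subspace $B_p\subseteq\F^b$ for each $p\in P$, and for each $j\in[b]$ a partition of $P$ into at most $\rho|P|$ sets, called \emph{$j$-teams}. We require that for every $j$-team $T$, the vector $e_j$ is a sum of vectors, called \emph{shares}, each of which lies in $B_p$ for all but at most $\kappa$ players $p\in T$. Here $\kappa\ge1$.
\end{definition}

A design is applied to an array of Boolean variables $X_{j,\sigma,\ell}$, where $j\in[b]$, $\ell\in[\beta]$, and $\sigma$ ranges over a finite set. The variables with a given $(j,\sigma)$ form a \emph{block}, and those with a given $\sigma$ form a \emph{slab}. Thus a slab consists of $b$ blocks. For $u\in\F^b$ put
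\[
u\cdot X_{\sigma,\ell}=\sum_{j\in[b]}u_jX_{j,\sigma,\ell}.
\]
Fix a basis of each $B_p$. The \emph{view} of $p$ on slab $\sigma$ is the list of the $\beta\dim B_p$ values $u\cdot X_{\sigma,\ell}$, with $u$ in this basis and $\ell\in[\beta]$. The view of a tuple of players consists of the views of all its members on all slabs.

A polynomial has \emph{type $(D,\Delta)$}, with respect to a partition of its variables, if its degree is at most $\Delta$ and each of its monomials involves at most $D$ parts. For a polynomial in a view, we partition the variables by slab.

\subsection{A Compression Step}

All three theorems rest on the following lemma. For Theorem~\ref{thm:circuit}, the case $D=\Delta=\kappa=\beta=1$ is enough.

\begin{lemma}\label{lem:step}
Take a $(b,\rho,\kappa)$-design over a field with at least $|P|$ elements, and integers $D,\Delta,E\ge1$. Put $f=2E-1$ and $Q=P^{fD}$. There is a matrix $W$, with rows indexed by $Q$, that has
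\begin{itemize}
\item at most $D2^f\,b\,(\kappa\Delta\rho)^E\,|Q|$ columns, and
\item at most $D2^f\,b\,(\kappa\Delta)^E$ nonzero entries in each row,
\end{itemize}
with the following property. For any polynomials $(y_q)_{q\in Q}$ of type $(D,\Delta)$ with respect to blocks, there are polynomials $g_q$ and $h_r$ of type $(D,f\Delta)$ with respect to slabs, such that for all Boolean $X$ and all $q\in Q$,
\begin{equation}\label{eq:step}
y_q(X)=g_q(\text{view of }q)+\sum_rW_{q,r}\,h_r(X).
\end{equation}
\end{lemma}

Label the players by distinct field elements $\lambda_p$. For $j\in[b]$, let $\cC_j\subseteq\F^P$ be the list of vectors
\[
p\mapsto\one_T(p)\,\lambda_p^{\,e},\qquad T\text{ a $j$-team},\quad 0\le e<\kappa\Delta,
\]
with $\lambda^0=1$. The list has at most $\kappa\Delta\rho|P|$ vectors, and each player is in the support of at most $\kappa\Delta$ of them. Put $C_j=\spn\cC_j$. By interpolation, any values prescribed on at most $\kappa\Delta$ players of a $j$-team $T$ are attained by a vector of $C_j$ supported on $T$.

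The first claim produces a guess whose error lies in $C_j$.

\begin{claim}\label{cl:guess}
Let $\mu$ be a monomial of degree $d\le\Delta$ in the variables of block $(j,\sigma)$, and let $p^*\in P$. There is a vector $z=(z_p)_{p\in P}$, where $z_p$ is a polynomial of degree at most $d$ in the view of $p$ on slab $\sigma$, such that for every $X$,
\[
z(X)\in\mu(X)\,\one_{p^*}+C_j .
\]
\end{claim}
\begin{proof}
Let $T$ be the $j$-team of $p^*$, and write $e_j=\sum u$ as the sum of its shares. Substitute $X_{j,\sigma,\ell}=\sum_u u\cdot X_{\sigma,\ell}$ into $\mu$ and expand. This gives $\mu=\sum_\nu\nu$, where each term $\nu$ is a product of $d$ values of the form $u\cdot X_{\sigma,\ell}$.

Let $N_\nu$ be the set of $p\in T$ for which some share occurring in $\nu$ is not in $B_p$. Then $|N_\nu|\le\kappa\Delta$. Choose $c_\nu\in C_j$, supported on $T$, that agrees with $\one_{p^*}$ on $N_\nu$, and put
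\[
z(X)=\sum_\nu\nu(X)\,(\one_{p^*}-c_\nu).
\]
The vector $\one_{p^*}-c_\nu$ is supported on $T\setminus N_\nu$. For a player in that set, every factor of $\nu$ is a linear function of the view. So $z_p$ has the required form. Finally, $z-\mu\one_{p^*}=-\sum_\nu\nu\,c_\nu\in C_j$.
\end{proof}

The second claim takes the vote. For a subspace $C\subseteq\F^P$, let $C^{[E]}\subseteq(\F^P)^{\otimes f}$ be the span of all tensors $v_1\otimes\dots\otimes v_f$ in which at least $E$ factors lie in $C$. For two lists $v,\phi$ of $f$ vectors and $J\subseteq[f]$, let $[v,\phi]_J$ be the tensor product whose $l$-th factor is $v_l$ if $l\in J$ and $\phi_l$ otherwise.

\begin{claim}\label{cl:vote}
Let $y\in\{0,1\}$, and suppose that $z_l\in y\phi_l+C$ for all $l\in[f]$. With the coefficients $m_J$ of Fact~\ref{fact:maj},
\[
\sum_{J\subseteq[f]}m_J\,[z,\phi]_J\ \in\ y\,\phi_1\otimes\dots\otimes\phi_f+C^{[E]} .
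\]
\end{claim}
\begin{proof}
Put $\epsilon_l=z_l-y\phi_l\in C$. Let $\Theta$ be the linear map from multilinear polynomials in $t_1,\dots,t_f$ to tensors that sends $\prod_{l\in I}t_l$ to $[\epsilon,\phi]_I$. By multilinearity of the tensor product, $\Theta$ sends $\prod_{l\in J}(y+t_l)$ to $[z,\phi]_J$. The sum in the claim is therefore $\Theta\big(M(y+t_1,\dots,y+t_f)\big)$. By Fact~\ref{fact:maj}, this is $y\,\Theta(1)$ plus a combination of tensors $[\epsilon,\phi]_I$ with $|I|\ge E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Index the $fD$ coordinates of $Q$ by $[D]\times[f]$, and identify $\F^Q$ with $(\F^P)^{\otimes fD}$. For each $a\in[D]$, each $j\in[b]$ and each $I\subseteq\{a\}\times[f]$ with $|I|=E$, let $W$ have as columns all tensor products with a vector from $\cC_j$ in each position of $I$ and a unit vector in each other position. There are at most $Db2^f$ triples $(a,j,I)$. Each contributes at most $(\kappa\Delta\rho)^E|Q|$ columns, and at most $(\kappa\Delta)^E$ nonzero entries to any row. This gives the two bounds.

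We claim that there are $g_q$ of the stated type such that
\begin{equation}\label{eq:span}
y(X)-g(X)\text{ lies in the column span of $W$ for every Boolean $X$.}
\end{equation}
This statement is linear in $y$. So we may assume that $y=\mu\one_{q^*}$ for a single monomial $\mu$ and a single tuple $q^*=(p^*_{a,l})$. Write $\mu=\mu_1\cdots\mu_D$, where $\mu_a$ is a monomial, possibly $1$, in a single block $(j_a,\sigma_a)$.

Put $\phi_{a,l}=\one_{p^*_{a,l}}$, and let $z_{a,l}$ be the vector that Claim~\ref{cl:guess} gives for $\mu_a$ and $p^*_{a,l}$. Define
\[
Z_a=\sum_{J\subseteq[f]}m_J\,[z_{a,\cdot},\phi_{a,\cdot}]_J,\qquad g=Z_1\otimes\dots\otimes Z_D .
\]
The entry $g_q$ is a polynomial of degree at most $f\sum_a\deg\mu_a\le f\Delta$ in the view of $q$ on the slabs $\sigma_1,\dots,\sigma_D$. For Boolean $X$ we have $\mu_a(X)\in\{0,1\}$, so Claim~\ref{cl:vote} gives
\[
Z_a(X)\in\mu_a(X)\,\phi_{a,1}\otimes\dots\otimes\phi_{a,f}+C_{j_a}^{[E]} .
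\]
Expand the product over $a$. The leading term is $\mu(X)\one_{q^*}$. Every other term has, for some $a$, its $a$-th factor in $C_{j_a}^{[E]}$, and so lies in the column span of $W$. This proves \eqref{eq:span}.

Finally, choose a matrix $W^+$ with $WW^+v=v$ for all $v$ in the column span, and put $h=W^+(y-g)$. Then \eqref{eq:step} holds. The view on a slab is linear in the variables of that slab, so each $y_q-g_q$, and hence each $h_r$, has type $(D,f\Delta)$ with respect to slabs.
\end{proof}

\subsection{Circuits with $O(n^{1.999})$ Wires}

\begin{lemma}\label{lem:d1}
Let $m$ be a multiple of $100$ and $b=\binom m{0.3m}$. Over any field there is a $(b,2^{-0.083m},1)$-design with $2^m$ players, in which each $B_p$ is spanned by at most $2^{0.842m}$ vectors from a common list of $2^m$ vectors.
\end{lemma}
\begin{proof}
Index the coordinates of $\F^b$ by the sets $S\subseteq[m]$ of size $0.3m$. For $v\subseteq[m]$ put $\pi_v=\sum_{S\subseteq v}e_S$. The players are the sets $p\subseteq[m]$, and
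\[
B_p=\spn\{\pi_v:\ |v\triangle p|\le0.27m\}.
\]
The bound on the spanning set follows from $\Ent(0.27)<0.842$.

Fix $S$, and partition the players into the subcubes $K=\{v:v\setminus S=Y\}$. In each of them,
\[
e_S=\sum_{v\in K}(-1)^{|S\setminus v|}\,\pi_v .
\]
Indeed, if $S'\ne S$, then toggling an element of $S\setminus S'$ in $v$ cancels the occurrences of $e_{S'}$ in pairs. The vector $e_S$ occurs only for $v=S\cup Y$. We take the terms of this sum as shares.

If $p\in K$ and $\pi_v\notin B_p$, then $p$ is at distance less than $0.03m$ from $v\triangle S$. Two such players are at distance less than $0.06m=0.2|S|$. Partition $K$ into teams by Fact~\ref{fact:greedy} with $\alpha=0.2$. Then each share is missed by at most one player of each team. The number of teams in $K$ is at most $2^{-(1-\Ent(0.2))0.3m}|K|\le2^{-0.083m}|K|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
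Work over a prime field of size between $n+1$ and $2n$. The value $(Ax)_i$ in this field determines the integer $\langle A_i,x\rangle$, and hence the answer both over $\F_2$ and over the Boolean semiring.

Let $m$ be the largest multiple of $100$ with $2^{21m}\le n$, so that $2^m=\Theta(n^{1/21})$. Use the design of Lemma~\ref{lem:d1}. Since $0.881<\Ent(0.3)<0.882$,
\[
2^{0.881m}/(m+1)\le b\le2^{0.882m}.
\]
Pad $x$ with zeros and cut it into $\lceil n/b\rceil$ slabs, with blocks of one bit. Take $D=\Delta=1$ and $E=11$, so that $|Q|=2^{21m}\le n$. Pad $A$ with fewer than $n$ zero rows, split the rows into groups of size $|Q|$, and apply Lemma~\ref{lem:step} to each group. The total number of polynomials $h_r$ is
\[
O\big(n\,b\,2^{-11\cdot0.083m}\big)=O\big(n\,2^{-0.031m}\big).
\]

The middle layer computes the following field elements, using $O(\log n)$ gates for each.
\begin{itemize}
\item All values $h_r(x)$. This takes $\tilde O(n^22^{-0.031m})$ wires.
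\item All values $\pi_v\cdot X_\sigma$. There are $2^m\lceil n/b\rceil$ of them and each depends on $b$ inputs, so this takes $\tilde O(n2^m)$ wires.
\end{itemize}
An output gate reads all the $h_r(x)$, and the values $\pi_v\cdot X_\sigma$ that span the views of its $21$ players. The latter number at most $21\cdot2^{0.842m}\lceil n/b\rceil=\tilde O(n2^{-0.039m})$. By \eqref{eq:step}, these values determine its output. The total number of wires is $\tilde O(n^{2-0.031/21})=O(n^{1.999})$.
\end{proof}

\subsection{A Design in the Common Bits Model}

The players of Lemma~\ref{lem:d1} read linear forms, and there are more of these forms than there are inputs. For Theorem~\ref{thm:main}, each player must read actual input bits, apart from a few linear forms shared by everyone.

\begin{lemma}\label{lem:d2}
Let $c=1/25000$, let $L$ be a large multiple of $100$, and let $b=101^L$. Over any field there is a $(b,b^{-c},1)$-design with at most $b^{16}$ players, in which
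\[
B_p=V+\spn\{e_v:v\in R_p\},\qquad\dim V\le b^{1-c},\qquad|R_p|\le b^{1-c}.
\]
The subspace $V$ does not depend on $p$. The sets $R_p$ and the teams do not depend on the field.
\end{lemma}
\begin{proof}
Put $\eta=e^{-L/5000}$. Since $\ln101<5$, we have $3\eta\le b^{-c}$ for large $L$. Identify $[b]$ with $[101]^L$ and $\F^b$ with $(\F^{101})^{\otimes L}$. Let $\one\in\F^{101}$ be the all-ones vector.

\emph{The subspaces.} Let $V$ be the span of the tensors $u_1\otimes\dots\otimes u_L$ in which at least $0.02L$ factors equal $\one$. Extend $\one$ to a basis of $\F^{101}$. Then $V$ is spanned by the basis tensors with at least $0.02L$ factors $\one$. As $1/101<0.01$, Fact~\ref{fact:tail} gives $\dim V\le\eta b$.

A player is a tuple $p=(S_1,\dots,S_L)$ of $50$-element subsets of $[101]$. There are at most $2^{101L}\le b^{16}$ players. Let
\[
R_p=\{v\in[101]^L:\ v_a\in S_a\text{ for at least }0.52L\text{ indices }a\}.
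\]
Again Fact~\ref{fact:tail} gives $|R_p|\le\eta b$.

\emph{The teams.} Fix $j\in[101]^L$, and let $Z(p)=\{a:j_a\notin S_a\}$. For a uniform player, $|Z(p)|$ is binomial with mean $51L/101$. So all but a $2\eta$ fraction of the players satisfy
\begin{equation}\label{eq:typical}
0.48L\le|Z(p)|\le0.52L .
\end{equation}
Each player violating \eqref{eq:typical} forms a team alone, with the single share $e_j$.

For $a\in Z(p)$, we may replace $S_a$ by $[101]\setminus(S_a\cup\{j_a\})$. This is an involution, and it preserves $Z(p)$. These replacements partition the remaining players into cubes. In one cube, $Z=Z(p)$ is fixed, and so is $S_a$ for $a\notin Z$. For $a\in Z$ there are two choices $S_a^0,S_a^1$, so we identify the cube with $\{0,1\}^Z$. Partition it into teams by Fact~\ref{fact:greedy} with $\alpha=1/4$. Teammates are then at distance more than $|Z|/4\ge0.12L$. The number of teams is at most a $2^{-(1-\Ent(1/4))0.48L}\le\eta$ fraction of the size of the cube. Altogether there are at most $3\eta|P|$ teams.

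\emph{The shares.} We have $e_j=e_{j_1}\otimes\dots\otimes e_{j_L}$. For each $a\in Z$, substitute
\[
e_{j_a}=\one-\one_{S_a^0}-\one_{S_a^1}
\]
and expand. The terms are our shares. They are indexed by $\omega\in\{*,0,1\}^Z$, where $*$ stands for the choice of $\one$.

If $\omega$ has at least $0.02L$ stars, its share lies in $V$. Otherwise let $\omega'$ be $\omega$ with every star replaced by $0$. Suppose a player $p$ of the cube agrees with $\omega'$ in at least $0.06L$ positions. Then $p$ agrees with $\omega$ in at least $0.04L$ positions. Every $v$ in the support of the share has $v_a\in S_a$ at these positions, and also at every $a\notin Z$. That makes at least $0.04L+(L-|Z|)\ge0.52L$ positions. So $v\in R_p$, and the share lies in $B_p$.

Every other player of the cube is at distance less than $0.06L$ from the complement of $\omega'$. A team contains at most one such player.
\end{proof}

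\subsection{Proof of the Main Theorem}

We apply Lemma~\ref{lem:step} repeatedly to its own advice. An output will depend on many advice polynomials of the next level. To pay for this, each level uses a much larger design than the one before.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to an extension if necessary, assume that $n\le|\F|\le n^{O(1)}$. Implicit constants depend only on $\gamma$ and $D$. With $c$ from Lemma~\ref{lem:d2}, set
\[
R=\Big\lceil\frac{64D}c\ln(2\gamma)\Big\rceil,\qquad\alpha=\frac c{512D},\qquad\alpha_i=\alpha\,(c/4)^{R+1-i}\quad(1\le i\le R).
\]
Let $b_i$ be the largest power of $101^{100}$ that is at most $n^{\alpha_i}$. Then $b_i=\Theta(n^{\alpha_i})$, and summing the geometric series gives
\begin{equation}\label{eq:geom}
b_1\cdots b_{i-1}\le n^{c\alpha_i/2},\qquad b_1\cdots b_R\le n^\alpha .
\end{equation}
Pad $x$ with zeros to a length $N\le2n$ divisible by $b_1\cdots b_R$. A \emph{level-$i$ block} is one of the consecutive runs of $b_1\cdots b_{i-1}$ variables. A level-$i$ slab is a level-$(i+1)$ block. At level $i$ we use the design of Lemma~\ref{lem:d2} with $b=b_i$, and call its shared subspace $V_i$. It has at most $b_i^{16}\le n$ players, so the field is large enough.

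\emph{The recursion.} At level $i$ we have a list $Y_i$ of $k_i\le n^\gamma$ polynomials of type $(D,\Delta_i)$ with respect to level-$i$ blocks, where $\Delta_i=O(1)$. Initially $Y_1=(y_1,\dots,y_k)$ and $\Delta_1=D$. If $k_i\le\sqrt n$, we stop.

Otherwise let $E$ be the largest integer with $b_i^{32DE}\le k_i$. Then $E\ge1$, because $b_i^{32D}\le\sqrt n$. Also $E=O(1)$, because $k_i\le n^\gamma$. The set $Q$ of Lemma~\ref{lem:step} has size at most $b_i^{16(2E-1)D}\le k_i$. Pad $Y_i$ with fewer than $k_i$ zero polynomials, split it into groups of size $|Q|$, and apply the lemma to each group. Let $Y_{i+1}$ be the list of all resulting polynomials $h_r$, one for each group and column. They have type $(D,\Delta_{i+1})$ with respect to level-$(i+1)$ blocks, where $\Delta_{i+1}=(2E-1)\Delta_i$.

By the maximality of $E$, we have $b_i^{E+1}>k_i^{1/(32D)}$. Also $b_i^2\le n^{2\alpha}\le k_i^{c/(128D)}$. Therefore, for large $n$,
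\[
k_{i+1}=O\big(k_i\,b_i^{1-cE}\big)=O\big(b_i^2\,k_i^{1-c/(32D)}\big)\le k_i^{1-c/(64D)}.
\]
Since $\gamma(1-c/(64D))^R\le1/2$, we stop after at most $R$ applications.

\emph{The common bits.} Let $h(x)$ contain the values of the final list. For each level $i$, let it also contain all values $u\cdot X_{\sigma,\ell}$ with $u$ in a basis of $V_i$. This is at most
\[
\sqrt n+\sum_iNb_i^{-c}=O(n^{1-c\alpha_1})
\]
field elements.

\emph{The direct bits.} Given $h(x)$, the view of a level-$i$ player $p$ is determined by the blocks $(v,\sigma)$ with $v\in R_p$. These contain at most $Nb_i^{-c}$ input bits. So each term $g_q$ at level $i$ can be evaluated from $h(x)$ and $O(n^{1-c\alpha_i})$ input bits.

By \eqref{eq:step}, a polynomial of $Y_i$ equals one such term plus a linear combination of $O(b_i)$ polynomials of $Y_{i+1}$. Unroll this identity. An original output is a linear combination of values of the final list and, for each $i$, of $O(b_1\cdots b_{i-1})$ terms $g_q$ from level $i$. By \eqref{eq:geom}, it needs
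\[
\sum_iO\big(n^{c\alpha_i/2}\cdot n^{1-c\alpha_i}\big)=O\big(n^{1-c\alpha_1/2}\big)
\]
input bits. Which bits these are depends only on the sets $R_p$ and the teams, and not on the polynomials or the field. The theorem follows with $\delta=c\alpha_1/3$.
\end{proof}

\subsection{Data Structures with $n^\eps$ Probes}

For Theorem~\ref{thm:probes} we need a design whose subspaces are very small.

\begin{lemma}\label{lem:d3}
For every integer $\kappa\ge3$ there are $c\in(0,1)$, $C\ge1$ and an integer $b_0>1$ such that, for every positive power $b$ of $b_0$ and over any field, there is a $(b,b^{-c},\kappa)$-design with at most $b^C$ players and $\dim B_p\le b^{3/\kappa}$ for all $p$.
\end{lemma}
\begin{proof}
Put $\Gamma=4^{\kappa^2}$ and $\Lambda=(2\Gamma)^\kappa$. Let $b=\Lambda^L$, where $L$ is a multiple of $\kappa^2$, and identify $\F^b$ with $(\F^\Lambda)^{\otimes L}$. A player is a tuple of colorings $\chi_1,\dots,\chi_L:[\Lambda]\to[\Gamma]$. There are $\Gamma^{\Lambda L}\le b^\Lambda$ players.

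Let $U_a\subseteq\F^\Lambda$ be spanned by the indicators of the color classes of $\chi_a$. Let $B_p$ be spanned by the tensors $u_1\otimes\dots\otimes u_L$ with $u_a\in U_a$ for all but at most $2L/\kappa$ indices $a$. Then $\dim B_p\le2^L\Gamma^L\Lambda^{2L/\kappa}=b^{3/\kappa}$.

Fix $j\in[\Lambda]^L$. Group together the players that differ only in the word $(\chi_a(j_a))_a\in[\Gamma]^L$. A given word agrees in at least $L/\kappa^2$ positions with at most $2^L\Gamma^{L-L/\kappa^2}=2^{-L}\Gamma^L$ words, itself included. Greedy coloring therefore splits each group into at most $2^{-L}\Gamma^L$ teams, in which distinct words agree in fewer than $L/\kappa^2$ positions. So $\rho=2^{-L}=b^{-c}$ with $c=1/\log_2\Lambda$.

Within a group, let $u_{a,t}$ be the indicator of $\{i\ne j_a:\chi_a(i)=t\}$. Then $e_{j_a}=\one-\sum_tu_{a,t}$. We always have $\one\in U_a$, and $u_{a,t}\in U_a$ unless $\chi_a(j_a)=t$. Expanding $e_j=\bigotimes_ae_{j_a}$ gives shares indexed by $\omega\in([\Gamma]\cup\{*\})^L$. Such a share lies in $B_p$ unless the word of $p$ agrees with $\omega$ in more than $2L/\kappa$ positions. If $\kappa$ teammates had such agreement, the union of their agreement sets would have size more than $2L-\binom\kappa2L/\kappa^2>L$, which is impossible.
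\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:probes}]
Fix an integer $\kappa\ge3$ with $3/\kappa<\eps$, and take $c,C,b_0$ from Lemma~\ref{lem:d3}. Let $b$ be the least power of $b_0$ with $b^\kappa\ge n$, so that $b=\Theta(n^{1/\kappa})$. Pad $x$ to length $b^\kappa$. Work over a prime field of size $n^{O(1)}$ with more than $\max\{n,b^C\}$ elements.

Put $\theta=c/(8C\kappa)$ and $\gamma_0=1/\theta$. Let $E$ be the largest integer with $b^{2CE\kappa}\le\sqrt k$. For $\gamma\ge\gamma_0$ and large $n$ we have $1\le E=O(1)$ and $b^2\le n\le k^\theta$. The maximality of $E$ then gives
\[
b^{1-cE}\le b^2k^{-2\theta}\le k^{-\theta}.
\]
We use Lemma~\ref{lem:step} with $D=1$, so that $|Q|^\kappa\le\sqrt k$. Pad the number of rows to a multiple of $|Q|^\kappa$, and index them by tuples $(q_1,\dots,q_\kappa,i')$ with each $q_a\in Q$.

There are $\kappa$ stages. After stage $a$ we maintain the following for each prefix $(q_1,\dots,q_a)$.
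\begin{itemize}
\item There is a Boolean string, determined by $x$ and the prefix, that consists of $b^{\kappa-a}$ blocks of $\tilde O(b^{3a/\kappa})$ bits each.
\item The answer to each row with this prefix is a polynomial of type $(1,O(1))$ in that string, plus a linear combination of $O(b)$ field elements that have already been stored.
\end{itemize}
For $a=0$ the string is $x$, with blocks of one bit.

To perform stage $a+1$, fix a prefix and group the blocks of its string into slabs of $b$ blocks. For each fixed $(q_{a+2},\dots,q_\kappa,i')$, apply Lemma~\ref{lem:step} to the polynomials indexed by $q_{a+1}$, and store the values of all the $h_r$. The string for the prefix $(q_1,\dots,q_{a+1})$ is the view of $q_{a+1}$ written in binary, with one block for each slab. An element of a prime field is a linear function of its binary digits, so $g_{q_{a+1}}$ becomes a polynomial of type $(1,O(1))$ in the new string. Block length grows by a factor $\tilde O(b^{3/\kappa})$, and each row uses $O(b)$ further stored elements. This maintains both properties.

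Each stage stores $O(kb^{1-cE})=O(k^{1-\theta})$ field elements. After the last stage we store the $|Q|^\kappa\le\sqrt k$ final strings, each of $\tilde O(b^3)=\tilde O(n^{3/\kappa})$ bits. The total is $\tilde O(k^{1-\theta}+\sqrt k\,n)\le k^{1-\theta/2}$ bits. A query reads one final string and $O(b)$ field elements, which is $\tilde O(n^{3/\kappa})\le n^\eps$ bits. Their positions depend only on the row index. The theorem follows with $\delta=\theta/2$.
\end{proof}

\section{Implications}\label{sec:implications}

\paragraph{Linearization and min-rank.}
In the common bits model, the \emph{width} is the length of $h(x)$ and the \emph{degree} is $\max_i|J_i|$. The linearization conjecture of \cite{JS11} asserts that a circuit in this model that computes a linear operator can be made linear without substantially increasing its width or degree.

The min-rank conjecture of \cite{JS11} concerns a matrix with entries in $\{0,1,*\}$ and a system $Ax=G(x)$ over $\F_2$. Here $A$ is a completion of the matrix, and $G_i$ depends only on the starred positions of row $i$. The conjecture asserts that the system has at most $2^{n-\Omega(r)}$ solutions, where $r$ is the least rank of a completion.

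\begin{corollary}\label{cor:minrank}
There is $\delta>0$ such that almost every $A\in\F_2^{n\times n}$ has both of the following properties.
\begin{enumerate}
\item[(a)] $A$ has a circuit of width and degree at most $n^{1-\delta}$, while every linear circuit for $A$ has width or degree greater than $n/8$.
\item[(b)] One can star at most $n^{1-\delta}$ entries in each row of $A$ so that every completion has rank greater than $n/8$, while some system $Ax=G(x)$ as above has at least $2^{n-n^{1-\delta}}$ solutions.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is Theorem~\ref{thm:main} together with Fact~\ref{fact:count}(a). For (b), star the positions $J_i$ in row $i$. The rank bound is again Fact~\ref{fact:count}(a). Let $h_0$ be the most frequent value of $h$, and put $G_i(x)=g_i(h_0,x|_{J_i})$. Every $x$ with $h(x)=h_0$ is a solution.
\end{proof}

\paragraph{Operators of bounded degree.}
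Almost all operators $\{0,1\}^n\to\{0,1\}^n$ need $\Omega(n^2)$ wires, even with arbitrary gates \cite{JS10}. No operator of bounded degree comes close to this.

\begin{corollary}
For every $D$ there is $\delta>0$ such that every polynomial map $\F_2^n\to\F_2^n$ of degree at most $D$ has a depth-2 circuit with $O(n^{2-\delta})$ wires.
\end{corollary}
\begin{proof}
Put $h(x)$ from Theorem~\ref{thm:main} and a copy of $x$ in the middle layer. Output gate $i$ computes $g_i$.
\end{proof}

\paragraph{The Multiphase Game.}
The restricted protocols of Ko and Weinstein \cite{KW20} let Alice use all of $A$ only in a message sent before Bob speaks. Dvo\v{r}\'ak and Loff \cite{DL20} extended their approach to an $\Omega(n)$ bound for inner product. Once Alice may use $A$ after hearing from Bob, that bound fails.

\begin{corollary}\label{cor:game}
Consider the Multiphase Game for inner product modulo $2$, or for any other Boolean function of the integer $\langle A_i,x\rangle$. It has deterministic protocols, in which Bob sends one message and Alice announces the answer, with the following costs.
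\begin{enumerate}
\item[(a)] For every $\gamma$ there is $\delta>0$ such that $|U|\le n^{1-\delta}$ and $|\Pi|=O(n^{1-\delta})$ whenever $k\le n^\gamma$.
\item[(b)] For every $\eps>0$ there is $\delta>0$ such that $|U|\le k^{1-\delta}$ and $|\Pi|\le n^\eps+1$ whenever $k=n^\gamma$ for a large enough constant integer $\gamma$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), apply Theorem~\ref{thm:main} with $D=1$, with $\gamma\ge2$, and with a prime field of size between $n+1$ and $2n$. Charlie sends $h(x)$. Bob forwards it together with $x|_{J_i}$, which he can do because $J_i$ does not depend on $A$. Alice knows $A$ and evaluates $g_i$. For (b), Charlie sends the memory of Theorem~\ref{thm:probes}, and Bob forwards the bits probed by query $i$.
\end{proof}

\section{Discussion}\label{sec:discussion}

\paragraph{What remains open.}
Our constructions do not contradict the dynamic Multiphase Conjecture. There the matrix is stored in memory, and the update and query algorithms pay for reading it. Our polynomials $g_q$ and $h_r$ depend on $A$ and have very many coefficients. This is how they escape the counting argument, and it also means that they give no fast algorithm.

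We have not optimized the exponents, and the one in Theorem~\ref{thm:main} is very small. Theorem~\ref{thm:circuit} leaves the worst-case wire complexity of a linear operator between near-linear and $n^{1.999}$. Theorem~\ref{thm:main} does not reach the degree $n^{\eps}$ that appears in Valiant's depth reduction.

Finally, Theorem~\ref{thm:main} gives nearly optimal space and Theorem~\ref{thm:probes} gives $n^\eps$ query time, but we do not know how to get both at once. The obstacle is that compressing the advice merges blocks, and merged blocks can no longer be sketched cheaply. \Pat's reduction to dynamic problems needs a lower bound only in this combined range, so the following question now seems to be the central one:
\begin{quote}
For all constants $\gamma$ and $\eps>0$, does every $n^\gamma\times n$ matrix have a data structure with $n^{1+\eps}$ bits and $n^\eps$ probes?
\end{quote}

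\end{document}
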